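# Complete asymptotic expansion for the excursion probability of non-smooth Gaussian fields on spheres and manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a centered, unit-variance Gaussian field on a Riemannian manifold. Assume that its covariance has an expansion $1-cd^\alpha+\cdots$ in powers of the geodesic distance, with $0<\alpha<2$. For a compact domain $T$ with smooth, possibly empty, boundary, we expand $\mathbb P\{\sup_TX\ge u\}$ to all orders as $u\to\infty$. The first term is Pickands' approximation. Every term is a Hermite function of $u$, in general of fractional order, times an integral of universal geometric invariants. These begin with the volume, the boundary area, and the scalar and mean curvatures. The result is a counterpart for non-smooth fields of the expected Euler characteristic approximation, and it gives the rate of convergence in Pickands' theorem. The proof rests on bounds for all derivatives of an expected Gaussian maximum with respect to the covariance, obtained from a counting argument for Boolean functions.

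## 1. Introduction

The excursion probability $\mathbb P\{\sup_{x\in T}X(x)\ge u\}$ of a Gaussian field determines $P$-values and simultaneous confidence regions in many statistical problems. What is known about it depends on the regularity of $X$. For smooth fields, Sun [23] found two terms by the tube method. Taylor, Takemura and Adler [24] proved that the expected Euler characteristic of the excursion set approximates it with an exponentially small relative error. That expectation is a sum of Hermite functions of $u$ weighted by the Lipschitz–Killing curvatures of $T$; see Adler and Taylor [1].

For non-smooth fields the theory starts with Pickands [16]. It was developed by Qualls and Watanabe [20], Piterbarg [17], Mikhaleva and Piterbarg [15] and Chan and Lai [5]. If the covariance is $1-cd^\alpha(x,y)(1+o(1))$ near the diagonal and $T$ has dimension $N$, then
$$
\mathbb P\Big\{\sup_{T}X\ge u\Big\}=c^{N/\alpha}H_{\alpha,N}\operatorname{Vol}(T)\,u^{2N/\alpha}\Psi(u)\,(1+o(1)),\tag{1.1}
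$$
where $H_{\alpha,N}$ is Pickands' constant and $\Psi(u)=(\sqrt{2\pi}\,u)^{-1}e^{-u^2/2}$. This is due to Cheng and Xiao [8] on the sphere and to Cheng [7] on Riemannian manifolds. Qiao [19] and Piterbarg [18] treat more general local structures. Both [8] and [7] point out the gap between the two theories: (1.1) has a single term, gives no rate, and ignores the boundary of $T$. To our knowledge, further terms have been established only for special models with $\alpha=1$ built from Brownian motion, such as that of Slepian [22]. This is so even when $T$ is an interval.

In this paper we obtain all the terms, for every $\alpha\in(0,2)$ and every $N$. The general statement is Theorem 3.3. When the covariance equals $1-cd^\alpha$ near the diagonal, it reads
$$
\mathbb P\Big\{\sup_{T}X\ge u\Big\}\simeq\sum_{j\ge0}c^{(N-j)/\alpha}\,\mathcal L_j(T)\,\Psi_{2(N-j)/\alpha}(u).\tag{1.2}
$$
Here $\Psi_\nu$ is the Hermite function obtained by applying $(-d/du)^\nu$ to the Gaussian tail. The coefficient $\mathcal L_0$ is $H_{\alpha,N}\operatorname{Vol}(T)$, and $\mathcal L_1$ is a positive multiple of the boundary area. The coefficient $\mathcal L_2$ combines the total scalar curvature and the total mean curvature. Setting $\alpha=2$ in (1.2) gives the same functions of $u$ as in the expected Euler characteristic. Corollary 3.5 gives the rate of convergence in (1.1), and the examples show that this rate is attained in standard models.

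After rescaling around a high point, $X$ is a small perturbation of a fractional Brownian field. The main difficulty is that the two laws are typically mutually singular, so there is no likelihood ratio to expand. We show instead that, on a grid of mesh $2^{-J}$, every derivative of the expected maximum with respect to the covariance grows only polynomially in $J$. The discretization error is exponentially small in $J$, and interpolation then yields Taylor coefficients of all orders in the continuum.

The derivative bound uses Razborov's proof [21] of Håstad's switching lemma [11]. It is a Gaussian version of Mansour's estimate [14] for Fourier coefficients of Boolean formulas; see also Lecomte and Tan [13]. For vectors with independent coordinates, bounds of this kind go back to Bentkus [3] and Anderson, Hall and Titterington [2]. First-order perturbations of suprema around Brownian motion were studied by Delorme, Rosso and Wiese [9] and by Bisewski, Dębicki and Rolski [4]. We describe the coefficients by invariants as is customary for heat kernels (Gilkey [10]).

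Some notation is used throughout. The index $\alpha\in(0,2)$ is fixed, $\zeta$ is a standard normal variable independent of everything else, and $\varphi$ is its density. We write $He_j$ for the Hermite polynomials and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. The positive constants $K$ and $a$ may change from line to line, and $a$ depends only on $N$ and $\alpha$. The sign $\simeq$ denotes an asymptotic expansion: for every $L$, a suitable finite partial sum approximates the left side up to $O(u^{-L}\Psi(u))$.

## 2. Perturbations of the fractional Brownian field

### 2.1. Preliminaries

We recall three facts.

**(F1)** (Dudley's bound and the Borell–TIS inequality; see [1].) Let $G$ be a continuous centered Gaussian field on a compact subset of $\{t\in\mathbb R^N:|t|\le r\}$, with $\mathbb E(G(s)-G(t))^2\le4|s-t|^\alpha$. Then, for $y\ge0$ and $0<h\le r$,
$$
\mathbb P\Big\{\max_{s,t}(G(t)-G(s))\ge y\Big\}\le Ke^{-ay^2/r^\alpha},\qquad
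\mathbb E\max_{|s-t|\le h}(G(t)-G(s))\le Kh^{\alpha/2}\sqrt{\log(2r/h)}.
$$

**(F2)** (Kim and Pollard [12], Lemma 2.6.) Let $G$ be a continuous Gaussian field on a compact metric space, with $\operatorname{Var}(G(s)-G(t))>0$ for $s\ne t$. Then $G$ has a unique maximum point almost surely.

**(F3)** (Chatterjee [6].) Let $G,G'$ be Gaussian vectors in $\mathbb R^n$ with equal means and $|\mathbb E(G_i-G_j)^2-\mathbb E(G'_i-G'_j)^2|\le\delta$ for all $i,j$. Then $|\mathbb E\max_i G_i-\mathbb E\max_i G'_i|\le\sqrt{\delta\log n}$.

For a Gaussian vector $W$ on a finite set $I$, with mean $m$ and positive definite covariance $\Sigma$, put
$$
V(m,\Sigma)=\mathbb E\Big(\max_{t\in I}W(t)\Big)^+.
$$
This function is smooth. The heat equation for the Gaussian density gives, for symmetric $\Gamma$,
$$
D_\Sigma V[\Gamma]=\frac12\sum_{s,t\in I}\Gamma(s,t)\frac{\partial^2V}{\partial m(s)\,\partial m(t)}.\tag{2.1}
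$$

### 2.2. Derivatives of the expected maximum

A subcube of $\{0,1\}^q$ is obtained by fixing some coordinates and leaving the others free. For a subcube $D$ write $\Delta_Df=\sum_{\omega\in D}(-1)^{\omega_1+\cdots+\omega_q}f(\omega)$. The next lemma is Razborov's encoding argument, in the form that we need.

**Lemma 2.1.** *Let $f=\prod_{i=1}^nf_i$, where $f_i:\{0,1\}^q\to\{0,1\}$ depends only on a set $A_i$ of at most $w$ coordinates. For $l\ge1$, at most $2^q(4w)^l$ subcubes $D$ of dimension $l$ satisfy $\Delta_Df\ne0$.*

**Proof.** Let $D_0=D$ be such a subcube. Suppose that $D_{h-1}$ has positive dimension and $\Delta_{D_{h-1}}f\neq0$. Then $f$ is not constant on $D_{h-1}$. Let $i_h$ be the least $i$ such that $f_i$ has a zero in $D_{h-1}$. This factor is not identically zero there. Hence the set $S_h$ of free coordinates of $D_{h-1}$ that lie in $A_{i_h}$ is nonempty.

Choose $\sigma_h\in\{0,1\}^{S_h}$ so that $f_{i_h}$ vanishes on $D_{h-1}\cap\{\omega_{S_h}=\sigma_h\}$. Choose $\pi_h\in\{0,1\}^{S_h}$ so that $D_h=D_{h-1}\cap\{\omega_{S_h}=\pi_h\}$ satisfies $\Delta_{D_h}f\ne0$. Continue until $D_h$ is a point. The sets $S_h$ then partition the free coordinates of $D$.

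Let $\omega^*\in D$ be the point that equals $\sigma_h$ on each $S_h$. For each element of $S_1,S_2,\ldots$ in turn, record its rank in $A_{i_h}$, its value under $\pi_h$, and whether it is the last element of $S_h$. There are at most $(4w)^l$ possible records.

The point $\omega^*$ and the record determine $D$. Indeed, suppose that $S_1,\ldots,S_{h-1}$ are known, and overwrite $\omega^*$ on these sets by $\pi_1,\ldots,\pi_{h-1}$. The new point lies in $D_{h-1}$, and the first factor vanishing at it is $f_{i_h}$. The record now gives $S_h$ and $\pi_h$. ∎

**Lemma 2.2.** *Let $\phi_1,\ldots,\phi_q:I\to[-1,1]$, with at most $w$ of them nonzero at any one point. Suppose that $\Sigma-\sum_p\phi_p\otimes\phi_p$ is nonnegative definite. Then, for all $m$ and $k\ge1$,*
$$
\sum_{p_1,\ldots,p_k}\big|D_m^kV(m,\Sigma)[\phi_{p_1},\ldots,\phi_{p_k}]\big|\le K_k\big(w\sqrt{\log 2q}\big)^{k+1}.
$$

**Proof.** Write $W=W'+\sum_p\xi_p\phi_p$, with $\xi$ standard normal in $\mathbb R^q$ and independent of $W'$. Put $F(\xi)=(\max_IW)^+$. Differentiating the density of $\xi$ shows that the summand is $|\mathbb E[F(\xi)H(\xi)]|$. Here $H$ is a product of nonconstant Hermite polynomials, of total degree $k$, in the coordinates $S=\{p_1,\ldots,p_k\}$.

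Take independent copies $\xi^0,\xi^1$ of $\xi$. For $\omega\in\{0,1\}^q$ put $\xi^\omega=(\xi_p^{\omega_p})_p$ and $\widetilde F(\omega)=F(\xi^\omega)$. Let $\Xi=1+\max_{p,i}|\xi^i_p|$, and let $D$ be the subcube through $\omega$ with free coordinates $S$. Nonconstant Hermite polynomials have mean zero, so $\mathbb E[F(\xi^{\omega'})H(\xi^\omega)]=0$ for $\omega'\in D\setminus\{\omega\}$. Therefore
$$
|\mathbb E[F(\xi)H(\xi)]|=|\mathbb E[\Delta_D\widetilde F\cdot H(\xi^\omega)]|\le K_k\,\mathbb E\big[\Xi^k|\Delta_D\widetilde F|\big].
$$
Average over $\omega$ and sum over $p_1,\dots,p_k$. Each $S$ arises from at most $k^k$ tuples, so the sum in the lemma is at most
$$
K_k\,\mathbb E\Big[\Xi^k\,2^{-q}\sum_{1\le\dim D\le k}|\Delta_D\widetilde F|\Big].
$$

The values of $\widetilde F$ lie in a subinterval of $[0,\infty)$ of length at most $2w\Xi$. Integrating over this interval, $\Delta_D\widetilde F=-\int\Delta_D\mathbf 1\{\widetilde F\le y\}\,dy$. For $y\ge0$,
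$$
\mathbf 1\{\widetilde F(\omega)\le y\}=\prod_{t\in I}\mathbf 1\Big\{W'(t)+\sum_p\xi_p^{\omega_p}\phi_p(t)\le y\Big\},
$$
and Lemma 2.1 applies to this product. We obtain the bound $K_kw^{k+1}\mathbb E\,\Xi^{k+1}$. Finally, $\mathbb E\,\Xi^{k+1}\le K_k(\log2q)^{(k+1)/2}$. ∎

We apply this to fields on a grid. For an integer $J\ge2$ let $R_J=\lceil J^{1/\alpha}\rceil$ and $Q_J=[-R_J,R_J]^N$. For a finitely supported signed measure $\mu$ on $\mathbb R^N$ define
$$
\|\mu\|^2=\int|\widehat\mu(\xi)|^2\langle\xi\rangle^{-N-\alpha}\,d\xi.
$$
Since $0<\alpha<2$,
$$
\|\delta_t\|\le K,\qquad\|\delta_s-\delta_t\|\le K|s-t|^{\alpha/2}.\tag{2.2}
$$
For a function $h$ and a kernel $\Gamma$ on $Q_J$, write $\Gamma(\mu,\mu')=\iint\Gamma\,d\mu\,d\mu'$ and
$$
\|h\|_J=\sup|\mu(h)|,\qquad\|\Gamma\|_J=\sup|\Gamma(\mu,\mu')|.
$$
The suprema are over measures of norm one supported in $Q_J$. By $J^{O(1)}$ we mean a quantity bounded by $KJ^K$.

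**Lemma 2.3.** *Let $I\subset Q_J\cap2^{-J}\mathbb Z^N$. Suppose that $\Sigma(\mu,\mu)\ge a_0\|\mu\|^2$ for all $\mu$ supported in $I$, where $a_0>0$. Then, for $k+l\ge1$, functions $h_i$ and symmetric kernels $\Gamma_i$ on $Q_J$,*
$$
\big|D_m^kD_\Sigma^lV(m,\Sigma)[h_1,\ldots,h_k,\Gamma_1,\ldots,\Gamma_l]\big|\le J^{O(1)}\prod_i\|h_i\|_J\prod_i\|\Gamma_i\|_J.
$$
*The constants depend only on $N,\alpha,a_0,k,l$.*

**Proof.** Take a smooth $\Lambda\ge0$ supported in $(-1,1)^N$ with $\sum_{i\in\mathbb Z^N}\Lambda(t-i)=1$. For $x\in Q_J\cap2^{-j}\mathbb Z^N$ put $\Lambda_{j,x}(t)=\Lambda(2^j(t-x))$. For each $j$ these functions sum to one on $Q_J$.

We define pairs $(\phi_p,\mu_p)$ by levels. At level $0$ they are $(\Lambda_{0,x},\delta_x)$. At level $j=1,\ldots,J$ they are
$$
\big(2^{-j\alpha/2}\Lambda_{j,x}\Lambda_{j-1,x'},\ \ 2^{j\alpha/2}(\delta_x-\delta_{x'})\big),
$$
for all $x,x'$ such that the product is not identically zero. By (2.2), $\|\mu_p\|\le K$. There are at most $e^{KJ}$ pairs, and at most $4^N(J+1)$ of the $\phi_p$ are nonzero at any point.

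The function $\sum_xh(x)\Lambda_{J,x}$ equals $h$ on $I$. Telescoping in $j$ therefore gives, on $I$ and $I\times I$ respectively,
$$
h=\sum_p\mu_p(h)\,\phi_p,\qquad\Gamma=\sum_{p,p'}\Gamma(\mu_p,\mu_{p'})\,\phi_p\otimes\phi_{p'}.\tag{2.3}
$$

Let $\sigma=(N+\alpha)/2$. Let $f=\sum y_p\phi_p$ be a sum over level $j$ with $\sum y_p^2=1$. The supports have bounded overlap, so the Sobolev norms satisfy $\|f\|_{H^i}\le K2^{j(i-\sigma)}$ for $i=0$ and $i=N+1$. By interpolation $\|f\|_{H^\sigma}\le K$, and hence $|\mu(f)|\le K\|\mu\|$. Taking the supremum over $y$ and summing over the levels,
$$
\sum_p\mu(\phi_p)^2\le KJ\|\mu\|^2\le K'J\,\Sigma(\mu,\mu)
$$
for $\mu$ supported in $I$, with $K'\ge1$. Thus Lemma 2.2 applies to the functions $(K'J)^{-1/2}\phi_p$. Use it for derivatives of order $k+2l$, together with (2.1) and (2.3). ∎

### 2.3. Local expansion

Let $\mathcal K$ be the space of symmetric kernels on $\mathbb R^N$ that are finite sums of terms
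$$
P_1(s)\,P_2(t-s)\,|t-s|^\lambda.
$$
Here $P_1$ is a polynomial, $P_2$ is a homogeneous polynomial, and $\lambda\in\mathbb R$ satisfies $\deg P_2+\lambda\ge\alpha$. These kernels vanish on the diagonal. The basic one is $\gamma_0(s,t)=|s-t|^\alpha$.

**Lemma 2.4.** *If $\Gamma\in\mathcal K$ or $\Gamma\equiv1$, then $\|\Gamma\|_J\le J^{O(1)}$ and $\|\Gamma(0,\cdot)\|_J\le J^{O(1)}$. If $\chi\in C_c^\infty(\mathbb R^N)$, then $\|\chi\|_J\le K$.*

**Proof.** Write $R=R_J$, and fix $\psi\in C_c^\infty$ equal to one on $[-2,2]^N$. For $f\in C_c^\infty$, the inequality $\langle\xi\rangle^{-1}\le2\langle\xi'\rangle\langle\xi-\xi'\rangle^{-1}$ gives
$$
\|f\mu\|\le K\|\mu\|\int|\widehat f(\xi)|\langle\xi\rangle^{(N+\alpha)/2}d\xi.
$$
With $f=P_1\psi(\cdot/R)$, we get $\|P_1\mu\|\le J^{O(1)}\|\mu\|$ for $\mu$ supported in $Q_J$.

It remains to treat a kernel $k(t-s)$, where $k$ is homogeneous of degree $\rho\ge\alpha$ and smooth away from $0$. We have $k\psi=\sum_{i\ge0}2^{-i\rho}k_1(2^i\cdot)$ with $k_1=k(\psi-\psi(2\cdot))\in C_c^\infty$. It follows that $|\widehat{k\psi}(\xi)|\le K\langle\xi\rangle^{-N-\rho}$. So the Fourier transform of $k\psi(\cdot/R)$ is bounded by $KR^{N+\rho}\langle\xi\rangle^{-N-\alpha}$. The same bound holds with $\rho=0$ when $k\equiv1$.

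Fourier inversion and the Cauchy–Schwarz inequality now bound $\|\Gamma\|_J$. Taking $\mu=\delta_0$ bounds $\|\Gamma(0,\cdot)\|_J$. The claim for $\chi$ also follows from the Cauchy–Schwarz inequality. ∎

For $b\in[-1,\infty]$ let $\mathbb H_b=\{t\in\mathbb R^N:t_N\ge-b\}$, so that $\mathbb H_\infty=\mathbb R^N$. Put $\ell_u=(\log u)^{2/\alpha}$ and $\mathbb B_u=\{|t|\le\ell_u\}$. The following is the main result of this section.

**Proposition 2.5.** *Let $\chi$ be smooth and supported in $\{|t|\le2\}$. For $l,k\ge0$ and $b\in[-1,\infty]$ there are $k$-linear forms $\mathcal D_{l,k}^{b,\chi}$ on $\mathcal K$, depending otherwise only on $N$ and $\alpha$, with the following properties.*

*(i) For fixed arguments, $\mathcal D_{l,k}^{b,\chi}$ is measurable in $b$, and $|\mathcal D_{l,k}^{b,\chi}-\mathcal D_{l,k}^{\infty,\chi}|\le K\exp(-|b|^\alpha/K)$.*

*(ii) Fix $L>0$, $\eta\in(0,1]$, an integer $n\ge L/\eta$, and a finite-dimensional normed subspace $E\subset\mathcal K$. Let $S\subset\mathbb R^N$ be compact, with $S\cap\mathbb B_u=\mathbb H_b\cap\mathbb B_u$. Let $Y$ be a continuous, centered, unit-variance Gaussian field on $S\cup\mathbb B_u$. Suppose that $\gamma(s,t)=u^2(1-\mathbb EY(s)Y(t))$ satisfies*
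$$
\tfrac12\gamma_0\le\gamma\le2\gamma_0,\qquad\sup_{\mathbb B_u\times\mathbb B_u}|\gamma-\gamma_0-\Gamma|\le u^{-5L}
$$
*for some $\Gamma\in E$ with $|\Gamma|\le u^{-\eta}$. Let $\tau$ be the maximum point of $Y$ on $S$. Then, as $u\to\infty$, uniformly in $b,S,Y,\Gamma$,*
$$
\frac{\mathbb E\big[\chi(\tau)\mathbf 1\{\max_SY\ge u\}\big]}{\Psi(u)}=\sum_{l+k\le n}u^{-2l}\,\mathcal D_{l,k}^{b,\chi}(\Gamma,\ldots,\Gamma)+O(u^{-L}),\tag{2.4}
$$
$$
\mathbb P\Big\{\max_{|t|\le2}Y(t)\ge u\Big\}=O(\Psi(u)).\tag{2.5}
$$

**Proof.** We condition on the value of the field at the origin, as Pickands did, but add noise to keep the conditional law non-degenerate. In the setting of (ii), let $v=u^{-2}$, $W=u(Y-u)$ and $Z=W(0)+\zeta$. Given $Z=z$, the field $W$ has mean and covariance
$$
\begin{aligned}
m(t)&=\frac{z-1-(1+vz)\gamma(0,t)}{1+v},\\
\Sigma(s,t)&=\frac{1+\gamma(0,s)+\gamma(0,t)-v\gamma(0,s)\gamma(0,t)}{1+v}-\gamma(s,t).
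\end{aligned}\tag{2.6}
$$
The density of $Z$ is $\Psi(u)\varrho_v(z)$, where
$$
\varrho_v(z)=(1+v)^{-1/2}\exp\Big(\frac{1-2z-vz^2}{2(1+v)}\Big).
$$
In Steps 1–3, $\theta=(v,\Gamma)\in\mathbb R\times E$ is a free parameter and $J$ is large. All estimates are uniform in $b$.

*Step 1. A finite-dimensional model.* Let $m_{z,\theta}$ and $\Sigma_\theta$ be given by (2.6) with $\gamma=\gamma_0+\Gamma$. The spectral representation of fractional Brownian motion gives
$$
\Sigma_0(\mu,\mu)=\widehat\mu(0)^2+a\int|\widehat\mu(\xi)-\widehat\mu(0)|^2|\xi|^{-N-\alpha}d\xi\ge2a_0\|\mu\|^2
$$
for some $a_0>0$.

By Lemma 2.4, for $|v|+|\Gamma|\le1/2$ and $|z|\le J$, the functions $m_{z,\theta}$, $\Sigma_\theta$ and each of their derivatives in $\theta$ have $\|\cdot\|_J$-norm at most $J^{O(1)}$. So there is $\kappa\ge2$ such that $|\theta|:=|v|+|\Gamma|\le J^{-\kappa}$ implies $\|\Sigma_\theta-\Sigma_0\|_J+\|\Gamma\|_J\le1/J$. For such $\theta$, (2.2) shows that on $Q_J$
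$$
\Sigma_\theta(\mu,\mu)\ge a_0\|\mu\|^2,\qquad\Sigma_\theta(\delta_s-\delta_t,\delta_s-\delta_t)\le4|s-t|^\alpha,\qquad|\Gamma|\le1\ \text{pointwise}.\tag{2.7}
$$

Let $V_J$ be the function $V$ for the set $I_J=\mathbb H_b\cap Q_J\cap2^{-J}\mathbb Z^N$. Define
$$
g_J(\theta)=\int_{-\sqrt J}^J\varrho_v(z)\,D_mV_J(m_{z,\theta},\Sigma_\theta)[\chi]\,dz,\qquad|\theta|\le J^{-\kappa}.
$$
On this range $\varrho_v(z)\le Ke^{-z}$, and each derivative of $\varrho_v(z)$ in $v$ is bounded by $J^{O(1)}e^{-z}$. Lemma 2.3 and the chain rule give, for every $n\ge0$,
$$
|D^ng_J(\theta)|\le J^{O(1)}e^{\sqrt J}.\tag{2.8}
$$

*Step 2. Comparison with the model.* Let $|\theta|\le J^{-\kappa}$ and $0\le\delta\le1$. Let $S$ be any compact set with $I_J\subset S\cap Q_J\subset\mathbb H_b$. Let $W$ be a continuous Gaussian field on $S$ whose mean and covariance are given by (2.6), with the same $v$ and with some $\gamma$ vanishing on the diagonal. Assume that $|\gamma-\gamma_0-\Gamma|\le\delta$ for pairs of points in $(S\cap Q_J)\cup\{0\}$. Assume also that, for distinct $s,t\in S$,
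$$
0<\operatorname{Var}(W(s)-W(t))\le4|s-t|^\alpha,\qquad\tfrac12|t|^\alpha-1\le\gamma(0,t)\le2|t|^\alpha+1.
$$
Let $\tau$ be the maximum point of $W$, which is unique by (F2). Put $U(z)=\mathbb E[\chi(\tau)\mathbf 1\{\max_SW\ge0\}]$. We claim that
$$
|U(z)|\le Ke^{-az^2}\qquad(z\le0),\tag{2.9}
$$
$$
\big|U(z)-D_mV_J(m_{z,\theta},\Sigma_\theta)[\chi]\big|\le Ke^{-aJ}+J^{O(1)}\delta^{1/4}\qquad(|z|\le J).\tag{2.10}
$$

For $z\le0$ and $|t|\le2$, the mean of $W(t)$ is at most $z/2$ and its variance is bounded. By (F1), $W$ reaches $0$ on $S\cap\{|t|\le2\}$ with probability at most $Ke^{-az^2}$. This proves (2.9).

Now let $|z|\le J$. The last basis vector $e_N$ lies in $I_J$, and $m(t)-m(e_N)\le-|t|^\alpha/4$ for $t\in S\setminus Q_J$. Apply (F1) to each shell $2^iR_J\le|t|\le2^{i+1}R_J$ together with the point $e_N$. This gives
$$
\mathbb P\{\tau\notin Q_J\}\le\sum_{i\ge0}Ke^{-a(2^iR_J)^\alpha}\le Ke^{-aJ}.
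$$
In proving (2.10) we may therefore replace $S$ by $S\cap Q_J$. Define
$$
f(y)=\mathbb E\Big(\max_S(W+y\chi)\Big)^+,\qquad f_J(y)=V_J(m_{z,\theta}+y\chi,\Sigma_\theta).
$$
Evaluating $W+y\chi$ at $\tau$ gives $f(y)\ge f(0)+yU(z)$ for all real $y$.

Each point of $S$ is within $\sqrt N2^{-J}$ of $I_J$, as one sees by rounding its coordinates up. The mean and covariance of $W$ differ from those of the model by at most $J^{O(1)}\delta$. By (2.2), $m_{z,\theta}$ and $\chi$ are $\alpha/2$-Hölder on $Q_J$ with constant $J^{O(1)}$. We pass from $S$ to $I_J$ by (F1). We then pass to the model by (F3), adding a coordinate equal to zero for the positive part. The result is
$$
\sup_{|y|\le1}|f(y)-f_J(y)|\le J^{O(1)}y_0^2,\qquad y_0=\max(2^{-J\alpha/4},\delta^{1/4}).
$$
Lemma 2.3 gives $|f_J''|\le J^{O(1)}$. Hence
$$
\pm y_0U(z)\le f(\pm y_0)-f(0)\le\pm y_0f_J'(0)+J^{O(1)}y_0^2,
$$
and (2.10) follows.

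*Step 3. Convergence of the Taylor coefficients.* Let $|\theta|\le(J+1)^{-\kappa}$. By (2.7), Step 2 applies with $\delta=0$ to the model on $S=I_{J+1}$. In this case $U(z)=D_mV_{J+1}[\chi]$. Use (2.10) on $[-\sqrt J,J]$, (2.9) on $[-\sqrt{J+1},-\sqrt J]$, and $|U|\le K$ on $[J,J+1]$. We obtain
$$
|g_{J+1}(\theta)-g_J(\theta)|\le Ke^{-aJ}.
$$

Fix $n$ and put $r=e^{-aJ/(n+1)}$, with this value of $a$. By the last bound and (2.8), the Taylor polynomial of degree $n$ of $g_{J+1}-g_J$ at $0$ is bounded by $Ke^{2\sqrt J}r^{n+1}$ on $\{|\theta|\le r\}$. All norms on polynomials of degree at most $n$ are equivalent. After rescaling, its coefficients are therefore bounded by $Ke^{2\sqrt J}r$. Thus the limits
$$
\mathcal D_{l,k}^{b,\chi}=\lim_{J\to\infty}\frac1{l!\,k!}\,\partial_v^lD_\Gamma^kg_J(0)\tag{2.11}
$$
exist, and for $l+k\le n$ the error at stage $J$ is $O(e^{-aJ/(2n+2)})$.

The derivatives at $0$ in given directions do not depend on the choice of $E$, so (2.11) defines forms on $\mathcal K$. They are bounded and measurable in $b$. Moreover, $g_J$ is the same for all $b\ge R_J$. Taking $J=\lfloor(b-1)^\alpha\rfloor$ for large $b$ proves (i).

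*Step 4. Proof of (ii).* Let $\theta=(u^{-2},\Gamma)$ and $J=\lceil A\log u\rceil$, where $A$ is a large constant. For large $u$ we have $Q_J\subset\mathbb B_u$ and $|\theta|\le2u^{-\eta}\le J^{-\kappa}$.

Step 2 applies to the conditional field with $\delta=u^{-5L}$. Its increments have variance at most $2\gamma$, and this variance is positive because $\zeta$ is independent of $Y$. The left side of (2.4) equals $\int\varrho_v(z)U(z)\,dz$, and $\varrho_v(z)\le Ke^{-z/(1+v)}$ for all $z$. By (2.9) and (2.10), this integral is
$$
g_J(\theta)+O\big(e^{-aJ}+J^{O(1)}e^{\sqrt J}u^{-5L/4}\big).
$$

Note that $J^{O(1)}e^{\sqrt J}=u^{o(1)}$. By (2.8), replacing $g_J$ by its Taylor polynomial of degree $n$ costs $u^{o(1)-\eta(n+1)}=O(u^{-L})$. Replacing the coefficients by their limits costs $O(e^{-aJ/(2n+2)})$. For $A$ large enough, all these errors are $O(u^{-L})$. This proves (2.4).

Finally, the proof of (2.9) applies to the whole ball $\{|t|\le2\}$. Integrating the resulting bound against $\varrho_v$ gives (2.5). ∎

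## 3. Non-smooth Gaussian fields on manifolds

### 3.1. Preliminaries

Let $(M,g)$ be a smooth $N$-dimensional Riemannian manifold without boundary, with geodesic distance $d$. Let $T\subset M$ be a compact $N$-dimensional submanifold with smooth, possibly empty, boundary. Let $X$ be a continuous, centered, unit-variance Gaussian field on $M$. We impose two conditions on its covariance $C$.

**(A1)** $C(x,y)<1$ for $x\ne y$.

**(A2)** There are $c>0$, real numbers $c_k$, and exponents $0<\beta_1\le\beta_2\le\cdots\to\infty$ such that, for every $L$,
$$
1-C(x,y)=c\,d^\alpha(x,y)\Big(1+\sum_{\beta_k<L}c_k\,d^{\beta_k}(x,y)+O(d^L(x,y))\Big)
$$
as $d(x,y)\to0$, uniformly on compact sets.

The remainder need not be differentiable. Condition (A2) holds for the powered exponential and generalized Cauchy models with $\alpha<2$, and for Matérn models with smoothness less than one. On the sphere it holds with either the geodesic or the chordal distance.

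We use two kinds of charts $\Pi$. A point of $M$ and an orthonormal frame at it determine a *normal chart*. A point of $\partial T$ and an orthonormal frame tangent to $\partial T$ determine a *boundary chart*. In a boundary chart the first $N-1$ coordinates are normal coordinates on $\partial T$, and the last is the signed distance to $\partial T$, positive inside $T$. In both cases $g_{ij}(0)=\delta_{ij}$.

A polynomial in the derivatives of the $g_{ij}$ at $0$ has *weight* $j$ if the orders of the derivatives in each monomial add up to $j$. We call it an *interior invariant* if its value in normal charts does not depend on the frame. *Boundary invariants* are defined in the same way. The following facts are classical (see [10]).

- Interior invariants of odd weight vanish.
- Interior invariants of weight $2$ are multiples of the scalar curvature $\operatorname{Scal}$.
- Boundary invariants of weight $1$ are multiples of the trace of the second fundamental form $\mathrm{II}$.

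Fix a smooth $\vartheta\ge0$ on $\mathbb R$ that vanishes on $[1,\infty)$ and satisfies $\int_{\mathbb R^N}\vartheta(|t|^2)\,dt=1$. Let $\Theta(x,y)$ be the Jacobian of $\exp_y$ at $\exp_y^{-1}x$. Put
$$
k_\varepsilon(x,y)=\vartheta\big(d^2(x,y)/\varepsilon^2\big)\big/\Theta(x,y).
$$
For small $\varepsilon$ and all $y\in T$,
$$
\varepsilon^{-N}\int_Mk_\varepsilon(x,y)\,dx=1.\tag{3.1}
$$

**Lemma 3.1.** *Let $\Pi$ be a chart of either kind, based in a fixed compact set. Put $d_\varepsilon(s,t)=\varepsilon^{-1}d(\Pi(\varepsilon s),\Pi(\varepsilon t))$. Let $\lambda\ge\alpha$, $n\ge1$ and $|s|,|t|\le r$, where $r\geq1$ and $\varepsilon r$ is small. Then, uniformly,*
$$
d_\varepsilon^\lambda(s,t)=\sum_{j<n}\varepsilon^j\Gamma_{j,\lambda}(s,t)+O\big(|s-t|^\lambda(\varepsilon r)^n\big),
$$
$$
k_\varepsilon(\Pi(\varepsilon s),\Pi(\varepsilon t))=\sum_{j<n}\varepsilon^j\chi_j(s,t-s)+O\big((\varepsilon r)^n\big).
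$$
*Here $\Gamma_{0,\lambda}=|s-t|^\lambda$, and $\Gamma_{j,\lambda}$ is a linear combination of fixed elements of $\mathcal K$. The function $\chi_j(s,h)$ is a linear combination of fixed products of a monomial in $s$ and a smooth function of $h$ supported in the unit ball. In both cases the coefficients are universal polynomials of weight $j$.*

**Proof.** The function $d^2$ is smooth near the diagonal and vanishes there to second order. With $h=t-s$, Taylor's formula gives
$$
d_\varepsilon^2(s,t)=\langle G(\varepsilon s,\varepsilon t)h,h\rangle,
$$
where the matrix $G$ is smooth, symmetric in its two arguments, and equal to the identity at $(0,0)$.

By the geodesic equation, the Taylor coefficients at $(0,0)$ of $G$ and of $\Theta$ are universal polynomials in the derivatives of $g$ at $0$. Replacing $g_{ij}(y)$ by $g_{ij}(\varepsilon y)$ multiplies the arguments of $G$ and $\Theta$ by $\varepsilon$. So the coefficients of order $j$ have weight $j$. It remains to apply Taylor's formula to
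$$
d_\varepsilon^\lambda=|h|^\lambda\Big(1+\frac{\langle(G-\mathrm{Id})h,h\rangle}{|h|^2}\Big)^{\lambda/2}\qquad\text{and}\qquad k_\varepsilon=\frac{\vartheta(\langle Gh,h\rangle)}{\Theta},
$$
noting that $k_\varepsilon$ vanishes for $|h|\ge2$. ∎

For real $\nu$ and $u$, define
$$
\Psi_\nu(u)=\frac1{2\pi i}\int_{1-i\infty}^{1+i\infty}\lambda^{\nu-1}e^{\lambda^2/2-\lambda u}\,d\lambda.
$$
Then $\Psi_0(u)=\mathbb P\{\zeta\ge u\}$, and $\Psi_j=He_{j-1}\varphi$ for integers $j\ge1$. Up to constant factors, these are the Euler characteristic densities of the smooth theory.

**Lemma 3.2.** *We have $|\Psi_\nu(u)|\le K_\nu e^{-u}$ for all real $u$, and*
$$
\Psi_\nu(u)\simeq u^\nu\Psi(u)\sum_{l\ge0}\frac{(-1)^l(\nu-1)(\nu-2)\cdots(\nu-2l)}{2^l\,l!}\,u^{-2l}.\tag{3.2}
$$
*For $0<r<1$,*
$$
\mathbb E\,\Psi_\nu\Big(\frac{u-\sqrt{1-r}\,\zeta}{\sqrt r}\Big)=r^{\nu/2}\Psi_\nu(u).\tag{3.3}
$$

**Proof.** The bound follows by taking absolute values in the integral. Moving the contour to $\operatorname{Re}\lambda=u>0$ gives $\Psi_\nu(u)=u^\nu\Psi(u)\,\mathbb E(1+i\zeta/u)^{\nu-1}$. Taylor's formula then gives (3.2). In (3.3), taking the expectation inside the integral turns the exponent into $\lambda^2/(2r)-\lambda u/\sqrt r$. Substitute $\lambda=\sqrt r\lambda'$ and move the contour back. ∎

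### 3.2. Excursion probability

Let $\mathbf n=(n_1,n_2,\ldots)$ range over sequences of nonnegative integers with finitely many nonzero terms. Write
$$
\mathbf c^{\mathbf n}=\prod_kc_k^{n_k},\qquad\mathbf n\cdot\beta=\sum_kn_k\beta_k,\qquad\nu(j,\mathbf n)=\frac{2(N-j-\mathbf n\cdot\beta)}{\alpha}.
$$
When $N=1$, integration over $\partial T$ means summation. We set $H_{\alpha,0}=1$.

**Theorem 3.3.** *There are interior invariants $\mathcal I_{j,\mathbf n}$ of weight $j$ and boundary invariants $\mathcal B_{j,\mathbf n}$ of weight $j-1$, with $\mathcal B_{0,\mathbf n}=0$, that depend only on $N$, $\alpha$ and $(\beta_k)$ and have the following property. Put*
$$
\mathcal L_{j,\mathbf n}(T)=\int_T\mathcal I_{j,\mathbf n}+\int_{\partial T}\mathcal B_{j,\mathbf n}.
$$
*If $X$ satisfies* (A1) *and* (A2)*, then for every $L>0$, as $u\to\infty$,*
$$
\mathbb P\Big\{\sup_{x\in T}X(x)\ge u\Big\}=\sum_{j+\mathbf n\cdot\beta<L}\mathbf c^{\mathbf n}\,c^{\nu(j,\mathbf n)/2}\,\mathcal L_{j,\mathbf n}(T)\,\Psi_{\nu(j,\mathbf n)}(u)+O\big(u^{2(N-L)/\alpha}\Psi(u)\big).\tag{3.4}
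$$
*The first of the coefficients $\mathcal L_j=\mathcal L_{j,\mathbf 0}$ are*
$$
\mathcal L_0(T)=H_{\alpha,N}\operatorname{Vol}(T),\qquad\mathcal L_1(T)=B_{\alpha,N}\operatorname{Area}(\partial T),
$$
$$
\mathcal L_2(T)=S_{\alpha,N}\int_T\operatorname{Scal}+S'_{\alpha,N}\int_{\partial T}\operatorname{tr}\mathrm{II}.
$$
*These constants depend only on $\alpha$ and $N$, and $B_{\alpha,N}\ge\frac12H_{\alpha,N-1}>0$.*

**Proof.** Put $\varepsilon=(cu^2)^{-1/\alpha}$ and $P(u)=\mathbb P\{\max_TX\ge u\}$. Let $T'$ be a compact neighborhood of $T$. For $F\in\{T,T'\}$, let $\tau_F$ be the maximum point of $X$ on $F$, which is unique by (A1) and (F2). Define
$$
e_F(x)=\mathbb E\big[k_\varepsilon(x,\tau_F)\mathbf 1\{\max_FX\ge u\}\big].
$$
By (3.1),
$$
P(u)=\varepsilon^{-N}\int_Te_{T'}(x)\,dx+\varepsilon^{-N}\int_M\big(e_T(x)-\mathbf 1_T(x)e_{T'}(x)\big)\,dx.\tag{3.5}
$$

*Step 1. Expansion of $e_F(x)$.* We write $x=\Pi(\varepsilon be_N)$ and choose a parameter $b'$ in one of two ways.

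- (a) Suppose that $x\in T$ and that the closed ball of radius $\varepsilon\ell_u$ about $x$ lies in $F$. Take a normal chart at $x$, with $b=0$ and $b'=\infty$.
- (b) Suppose that $x$ has signed distance $\varepsilon b$ from $\partial T$, where $-1\le b\le\ell_u$. Take a boundary chart at the nearest point of $\partial T$. Let $b'=b$ if $F=T$, and $b'=\infty$ if $F=T'$.

For a small fixed $r_0>0$, define
$$
Y(t)=X\big(\Pi(\varepsilon(t+be_N))\big),\qquad S=\big\{|t|\le r_0/\varepsilon:\ \Pi(\varepsilon(t+be_N))\in F\big\}.
$$
For large $u$, the set $S$ agrees with $\mathbb H_{b'}$ in $\mathbb B_u$.

Replace $F$ by the image of $S$ in the definition of $e_F(x)$. The random variable changes only if $X(y)\ge u$ and $X(y')\ge u$ at two points of $T'$ with $d(y,y')\ge r_0/4$. By (A1) and compactness, $\operatorname{Var}(X(y)+X(y'))$ is bounded away from $4$ for such pairs. By the Borell–TIS inequality, the change in $e_F(x)$ is $O(u^{-L}\Psi(u))$ for every $L$.

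Since $cu^2\varepsilon^\alpha=1$, condition (A2) gives $\frac12\gamma_0\le\gamma\le2\gamma_0$ for the field $Y$, if $r_0$ is small. Put $c_0=1$ and $\beta_0=0$. Given $L$, condition (A2) and Lemma 3.1 show that, for $L'$ large, $|\gamma-\gamma_0-\Gamma|\le u^{-5L}$ on $\mathbb B_u\times\mathbb B_u$, where
$$
\Gamma(s,t)=\sum_{0<j+\beta_k<L'}c_k\,\varepsilon^{j+\beta_k}\,\Gamma_{j,\alpha+\beta_k}(s+be_N,t+be_N).
$$
The translated kernels are polynomials in $b$ with values in a fixed finite-dimensional subspace of $\mathcal K$. Since $2/\alpha>1$ and $|b|\le\ell_u$, we have $|\Gamma|\le u^{-\eta}$ for large $u$, with $\eta=\min(1,\beta_1)$. Thus Proposition 2.5 applies.

Replace $k_\varepsilon$ by a long partial sum of $\sum_j\varepsilon^j\chi_j(be_N,t)$. By Lemma 3.1 and (2.5), this costs $O(u^{-L}\Psi(u))$. Apply (2.4) to each of the fixed functions that make up the $\chi_j$, and expand by multilinearity. Uniformly in $x$ and in the frame,
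$$
e_F(x)\simeq\Psi(u)\sum_{j,\mathbf n,l}\mathbf c^{\mathbf n}\,\varepsilon^{j+\mathbf n\cdot\beta}\,u^{-2l}\,a_{j,\mathbf n,l}(b,b').\tag{3.6}
$$
Each $a_{j,\mathbf n,l}(b,b')$ is a finite sum of products of three factors: a universal polynomial of weight $j$, a power of $b$, and a form $\mathcal D^{b',\chi}_{l,k}$ at fixed arguments. Only the last factor depends on $b'$. None of them depends on $c$ or on the $c_k$.

A change of frame acts linearly on the derivatives of $g$ and preserves weights. It does not change $e_F(x)$. By averaging (3.6) over frames, we may assume that the polynomials are invariants.

*Step 2. Integration.* Case (a) with $F=T'$ expands the first integral in (3.5) in terms of integrals of interior invariants.

Consider the second integral. Its integrand vanishes when $d(x,T)>\varepsilon$. When $x\in T$ and $d(x,\partial T)>\varepsilon\ell_u$, case (a) gives the same expansion for $e_T$ and $e_{T'}$. The integrand is then $O(u^{-L}\Psi(u))$ for every $L$. The remaining layer contributes
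$$
\varepsilon^{1-N}\int_{\partial T}\int_{-1}^{\ell_u}\big(e_T-\mathbf 1\{b\ge0\}e_{T'}\big)(\Pi(\varepsilon be_N))\,\sqrt{\det g(\varepsilon be_N)}\;db\,dx',
$$
where $\Pi$ is a boundary chart at $x'$.

Insert (3.6) and the Taylor expansion of $\sqrt{\det g}$. The coefficient of $(\varepsilon b)^i$ in the latter is a boundary invariant of weight $i$. The resulting integrals in $b$ have the form
$$
\int_{-1}^{\ell_u}b^p\big(\mathcal D_{l,k}^{b,\chi}-\mathbf 1\{b\ge0\}\mathcal D_{l,k}^{\infty,\chi}\big)\,db.
$$
By Proposition 2.5(i), replacing $\ell_u$ by $\infty$ gives a finite universal constant. The error is $O(e^{-(\log u)^2/K})$. Altogether,
$$
P(u)\simeq\sum_{j,\mathbf n,l}A_{j,\mathbf n,l}\,\mathbf c^{\mathbf n}\,c^{\nu(j,\mathbf n)/2}\,u^{\nu(j,\mathbf n)-2l}\,\Psi(u).\tag{3.7}
$$
Here $A_{j,\mathbf n,l}$ is the integral of an interior invariant of weight $j$ plus that of a boundary invariant of weight $j-1$. It does not depend on $c$ or on the $c_k$. Define $\mathcal L_{j,\mathbf n}(T)=A_{j,\mathbf n,0}$.

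*Step 3. Passage to Hermite functions.* Only finitely many terms of (3.7) have exponent above any given number. Relation (3.2) is triangular with leading coefficient one. We can therefore rewrite (3.7) as
$$
P(u)\simeq\sum_{j,\mathbf n,l}A'_{j,\mathbf n,l}\,\mathbf c^{\mathbf n}\,c^{\nu(j,\mathbf n)/2}\,\Psi_{\nu(j,\mathbf n)-2l}(u)=\sum_\sigma\Big(\sum_{l\ge0}p_{\sigma,l}\Big)\Psi_\sigma(u).\tag{3.8}
$$
Here $A'_{j,\mathbf n,0}=A_{j,\mathbf n,0}$, and the $A'_{j,\mathbf n,l}$ do not depend on $c$. The number $p_{\sigma,l}$ collects the coefficients with the given $l$ and with $\nu(j,\mathbf n)=\sigma+2l$. To prove (3.4), it suffices to show that $p_{\sigma,l}=0$ for $l\ge1$.

For $0<r<1$ let $X_r=\sqrt rX+\sqrt{1-r}\,\zeta$, and let $P_r(u)$ be its excursion probability. This field satisfies (A1) and (A2), with $rc$ in place of $c$ and with the same $c_k$. By (3.8), the coefficient of $\Psi_\sigma$ in the expansion of $P_r$ is $\sum_lr^{\sigma/2+l}p_{\sigma,l}$.

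On the other hand, $P_r(u)=\mathbb EP(w)$ with $w=(u-\sqrt{1-r}\,\zeta)/\sqrt r$. We may take this expectation term by term in (3.8). Indeed, by Lemma 3.2, the remainder after the terms with $\sigma>\sigma_0$ is bounded for all real $w$ by
$$
K\Psi_{\sigma_0}(w)+K'e^{-w}\mathbf 1\{w\le w_0\},
$$
for some $w_0$. The expectation of the first term is $O(\Psi_{\sigma_0}(u))$ by (3.3). That of the second is at most $\exp(-u^2/(2-2r)+O(u))$, which is negligible. By (3.3), the coefficient of $\Psi_\sigma$ is therefore also $r^{\sigma/2}\sum_lp_{\sigma,l}$.

Asymptotic expansions are unique, so the polynomial $\sum_lp_{\sigma,l}r^l$ is constant on $(0,1)$. This proves (3.4).

*Step 4. The first coefficients.* The form of $\mathcal L_0,\mathcal L_1,\mathcal L_2$ follows from the description of the invariants of low weight. For $\mathbf n=\mathbf 0$ only the kernels $\Gamma_{j,\alpha}$ enter, so the constants depend only on $\alpha$ and $N$.

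To study them, take $C(x,y)=\exp(-|x-y|^\alpha)$ on $\mathbb S^N\subset\mathbb R^{N+1}$. Comparison with (1.1), as proved in [8], Theorem 2.4, identifies the constant in $\mathcal L_0$. Next let $T$ be a closed hemisphere. Inclusion–exclusion gives
$$
2\,\mathbb P\Big\{\max_TX\ge u\Big\}-\mathbb P\Big\{\max_{\mathbb S^N}X\ge u\Big\}\ge\mathbb P\Big\{\max_{\partial T}X\ge u\Big\}.
$$
On the left, all interior terms of (3.4) cancel. Divide by $\operatorname{Area}(\partial T)\,u^{2(N-1)/\alpha}\Psi(u)$ and let $u\to\infty$. We obtain $2B_{\alpha,N}\ge H_{\alpha,N-1}$. ∎

**Remark 3.4.** We note the scope of the theorem.

- Like Pickands' constant, the higher constants are defined by limits, namely the limits (2.11) of finite-dimensional Gaussian integrals. We do not evaluate them in closed form.
- The remainder can be made smaller than any power of $u$ times $e^{-u^2/2}$. We do not claim that the series converges, or that the error is exponentially smaller as it is for smooth fields.
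- The coefficients $\mathcal L_0$ and $\mathcal L_1$ are multiples of the top two Lipschitz–Killing curvatures. We do not assert this for the later ones.

Combining (3.4) with (3.2) gives the rate in Pickands' approximation.

**Corollary 3.5.** *Assume* (A1) *and* (A2)*. Let $\rho=\min(\alpha,\beta_1)$ if $\partial T=\emptyset$, and $\rho=\min(\alpha,\beta_1,1)$ otherwise. Then the term $o(1)$ in* (1.1) *is $O(u^{-2\rho/\alpha})$. More precisely:*

*(i) If $\beta_1>\alpha$, and either $\partial T=\emptyset$ or $\alpha<1$, then this term equals*
$$
-\Big(\frac N\alpha-1\Big)\Big(\frac{2N}\alpha-1\Big)u^{-2}+o(u^{-2}).
$$

*(ii) If $\partial T\ne\emptyset$ and $\min(\alpha,\beta_1)>1$, then this term is asymptotic to*
$$
\frac{B_{\alpha,N}\operatorname{Area}(\partial T)}{H_{\alpha,N}\operatorname{Vol}(T)}\,(cu^2)^{-1/\alpha}.
$$

The coefficients in (A2) may also vary over $M$.

**Corollary 3.6.** *Replace $c_kd^{\beta_k}$ in* (A2) *by $f_k(x,y)\,d^{\beta_k-r_k}$, where $r_k\ge0$ is an integer. Suppose that $f_k$ is smooth and symmetric near the diagonal, with $f_k=O(d^{r_k})$. Then, under* (A1)*, expansion* (3.4) *holds with $\mathbf c^{\mathbf n}\mathcal L_{j,\mathbf n}(T)$ replaced by constants that may also depend on the $f_k$. The terms with $\mathbf n=\mathbf 0$ are unchanged.*

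**Proof.** By Taylor's formula in a chart, the $k$th term of $\gamma$ is now
$$
\varepsilon^{\beta_k}\sum_{|\iota|=r_k}f_{k,\iota}(\varepsilon s,\varepsilon t)\,(t-s)^\iota\,d_\varepsilon^{\alpha+\beta_k-r_k}(s,t),
$$
with smooth $f_{k,\iota}$. The expansion of $d_\varepsilon^\lambda$ in the proof of Lemma 3.1 is valid for every real $\lambda$. Hence this term expands in the powers $\varepsilon^{\beta_k+j}$. Each coefficient stays in a bounded subset of a finite-dimensional subspace of $\mathcal K$ and depends continuously on the chart. Steps 1–3 above now apply without further change, because $X_r$ has the same functions $f_k$ as $X$. ∎

### 3.3. Examples

Write $\omega_N$ for the volume of $\mathbb S^N$.

**Example 3.1.** The covariance $C=1-\frac2\pi d$ on $\mathbb S^N$ arises in Zuo's work [25] on the projection median. The Euler characteristic method does not apply to it, and [8] gives its leading term. Here $\alpha=1$ and all $c_k$ vanish. Theorem 3.3 gives a series in the functions $\Psi_{2N-4i}$, $i\ge0$. In particular,
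$$
\mathbb P\Big\{\sup_{\mathbb S^N}X\ge u\Big\}=\Big(\frac2\pi\Big)^NH_{1,N}\,\omega_N\,He_{2N-1}(u)\,\varphi(u)\,\big(1+O(u^{-4})\big).
$$
On $\mathbb S^2$, the factor $u^3$ in Pickands' approximation is thus corrected to $u^3-3u$. No new constant is needed for this correction.

**Example 3.2.** Let $C=e^{-cd^\alpha}$ on $\mathbb S^N$, with $0<\alpha\le1$. Then $\beta_k=k\alpha$ and $c_1=-c/2$. Write $\mathcal L_{0,(1,0,\ldots)}=h\operatorname{Vol}$. By (3.4), the factor $1+o(1)$ in (1.1) equals
$$
1-\Big[\Big(\frac N\alpha-1\Big)\Big(\frac{2N}\alpha-1\Big)+\frac h{2H_{\alpha,N}}\Big]u^{-2}+O(u^{-4}).
$$
The covariance $(1+cd^\alpha)^{-1}$ is larger than $C$ and has $c_1=-c$. Slepian's inequality therefore gives $h\ge0$. So the error in (1.1) has exact order $u^{-2}$ whenever $N>\alpha$.

For $e^{-c|x-y|^\alpha}$ on a smooth Euclidean domain with $1<\alpha<2$, Corollary 3.5(ii) shows that the exact order is $u^{-2/\alpha}$.

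**Example 3.3.** Let $X$ be stationary on $\mathbb R$ and satisfy (A1), with covariance equal to $1-c|t|^\alpha$ near $0$. All invariants of positive weight vanish, so the series has two terms. For every $L$,
$$
\mathbb P\Big\{\sup_{[0,\ell]}X\ge u\Big\}=c^{1/\alpha}H_{\alpha,1}\,\ell\,\Psi_{2/\alpha}(u)+2B_{\alpha,1}\Psi_0(u)+O(u^{-L}e^{-u^2/2}).
$$
For the covariance $(1-|t|)^+$ and $\ell=1$, Slepian's exact formula [22] gives $u\varphi(u)+2\Psi_0(u)+O(e^{-u^2})$. This agrees with the display, since $\Psi_2(u)=u\varphi(u)$ and $H_{1,1}=1$. It also shows that $B_{1,1}=1$.

**Example 3.4.** Let $X$ be the standardized spherical fractional Brownian motion of [8], with pole $o$ and Hurst index $\alpha/2\le1/2$. Let $T$ avoid $\pm o$, and put $f(x)=d(x,o)$. Then
$$
1-C(x,y)=\frac{d^\alpha(x,y)-\big(f^{\alpha/2}(x)-f^{\alpha/2}(y)\big)^2}{2\,(f(x)f(y))^{\alpha/2}}.
$$
Condition (A1) follows from the strict subadditivity of $t\mapsto t^{\alpha/2}$.

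Let $\tilde d$ be the distance of the metric $f^{-2}g$ on $\mathbb S^N\setminus\{\pm o\}$. The function $d^2/(f(x)f(y))-\tilde d^{\,2}$ is smooth near the diagonal and is $O(\tilde d^{\,3})$. Being symmetric, it is $O(\tilde d^{\,4})$. By the binomial series, Corollary 3.6 applies with $c=1/2$ and exponents $2-\alpha,2,4,\ldots$. Thus the excursion probability has a complete expansion, and for $\alpha<1$ it begins
$$
\begin{aligned}
\mathbb P\Big\{\sup_TX\ge u\Big\}={}&2^{-N/\alpha}H_{\alpha,N}\,\Psi_{2N/\alpha}(u)\int_Tf^{-N}\\
&+2^{-(N-1)/\alpha}B_{\alpha,N}\,\Psi_{2(N-1)/\alpha}(u)\int_{\partial T}f^{1-N}+O\big(u^{2(N-2+\alpha)/\alpha}\Psi(u)\big).
\end{aligned}
$$
To leading order, the first term is the approximation found in [8].
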